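\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{ex}{Example}
\newtheorem*{rmk}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\hi}{\widehat{\iota}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{Non-Commutative Integrability \\ of \\ Kontsevich's Matrix Inversion Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2011, Kontsevich considered the map on $n\times n$ matrices with non-commuting entries which
inverts each entry, transposes, and then inverts the whole matrix. He conjectured that, up to
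diagonal matrices, it has period three for $n=3$ and is a non-trivial integrable system for $n=4$.
Iyudu and Shkarin proved the first statement. We prove the second. When the entries are $N\times N$
matrices, the map has $4N^2+4N$ independent integrals, its square is Liouville integrable, and a
very general orbit is dense in two Jacobians of dimension $(2N-1)^2$. The proof places Kontsevich's
map, together with the square moves used for the Grassmann pentagram map, in a family of inversion
maps attached to pairs of bipartite graphs. We show that these maps are periodic for Dynkin graphs
and linearize on commutative algebraic groups for affine graphs. For all other graphs, when no space
is zero, their degrees grow exponentially at an explicit rate.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Matrix inversion and entrywise inversion generate a group of symmetries of lattice models, which
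Bellon, Maillard, and Viallet studied in 1991 \cite{BMV}. In 2011, Kontsevich \cite[\S3]{Kon}
proposed running the composition $\Phi$ of these operations on $n\times n$ matrices whose entries do
not commute. He conjectured that $\Phi^3$ is trivial up to diagonal matrices when $n=3$, and this was
proved by a direct calculation by Iyudu and Shkarin \cite{IS}. For $n=4$ he predicted ``a genuinely
nontrivial integrable system'', noting that with scalar entries a generic orbit is dense in two
elliptic curves. For $n\geq5$ and scalar entries, Bedford and Truong computed the exponential growth
rate of the degrees \cite{BT}.

Much of what is known about non-commutative integrable maps in many variables comes from networks.
Felipe and Mar\'i Beffa found a Lax representation for the Grassmann pentagram map \cite{FMB}.
Ovenhouse wrote that map as a sequence of non-commutative square moves and produced commuting
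invariants \cite{Ov}, leaving open their independence and maximality. The network approach was
developed further in \cite{AOS,GK}. A square move amounts to inverting a $2\times2$ matrix.
Kontsevich's map inverts a larger one, and we know of no earlier Lax representation for it with
non-commuting entries.

In this paper we prove Kontsevich's conjecture for $n=4$, including independence and maximality of
the integrals (\textbf{Theorem \ref{thm:main}}). We also explain why the sizes $3$, $4$, and $\geq5$
behave differently. We attach an inversion map to any pair of bipartite graphs. Cycles give square
moves, and stars with $n$ leaves give Kontsevich's map. The dynamics is then governed by the largest
eigenvalue $\nu$ of the graphs. It is periodic if $\nu<2$ (\textbf{Theorem \ref{thm:periodic}}), it
is a translation if $\nu=2$ (\textbf{Theorem \ref{thm:affine}}), and it has positive entropy if
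$\nu>2$ and no space is zero (\textbf{Theorem \ref{thm:wild}}). The stars with three and four leaves
are the diagrams $D_4$ and $\widetilde D_4$.

We borrow several ideas. Our connections on pairs of graphs are those of Ocneanu \cite{Ocn}, without
unitarity. The periodicity proof applies reflection functors to a product of two quivers, as in
Keller's proof of Zamolodchikov periodicity \cite{Kel}; Galashin and Pylyavskyy studied a parallel
trichotomy for $T$-systems \cite{GP}. The curve in \textbf{Proposition \ref{prop:twist}} is
Krichever's vacuum curve \cite{Kri}, and without a group action that proposition underlies
Korepanov's integrable system on $2\times2$ block matrices \cite{Kor}. Our main observation is that
the McKay correspondence turns every affine inversion map into an equivariant reduction of
Korepanov's system. For Kontsevich's map the group is a product of two quaternion groups. Finally,
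the degree count follows Halburd's method \cite{Hal}.

\subsection{Structure of the Paper}

In section 2, we define connections and their inversion maps.

In section 3, we prove periodicity for Dynkin graphs. This includes a new proof of the theorem of
Iyudu and Shkarin.

In section 4, we attach a sheaf on $\PP^1\times\PP^1$ to a connection on affine graphs, and show that
the inversion map tensors it with a line bundle.

In section 5, we write down the spectral curve of Kontsevich's $4\times4$ map, show that it is
smooth, and prove complete integrability.

In section 6, we compute the degree growth for the remaining graphs, and section 7 lists some open
questions.

We work over $\C$. A \emph{very general} point is one outside a countable union of proper
subvarieties.

\section{Connections and Inversion Maps}

\subsection{Kontsevich's Map}

For an $n\times n$ matrix $M$ over a ring, put
\[ I_1(M)=M^{-1},\qquad I_2(M)_{ij}=M_{ji},\qquad I_3(M)_{ij}=(M_{ij})^{-1}. \]
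Kontsevich's map is $\Phi=I_1\circ I_2\circ I_3$. It commutes with $M\mapsto D_LMD_R$ for invertible
diagonal matrices $D_L,D_R$, and is considered modulo this action.

\subsection{Connections on a Pair of Graphs}

Let $\Gamma$ and $\Gamma'$ be finite connected bipartite graphs, with at least one edge and without
multiple edges. The letters $a,a'$ denote black vertices of $\Gamma,\Gamma'$, the letters $b,b'$
denote white vertices, and $\sim$ denotes adjacency.

\begin{defn}
A \emph{connection} from $V$ to $W$ consists of finite-dimensional vector spaces $V_{aa'}$ and
$W_{bb'}$, and a linear map $V_{aa'}\to W_{bb'}$, called a \emph{component}, whenever $a\sim b$ and
$a'\sim b'$. The \emph{gauge group} $\prod\mathrm{GL}(V_{aa'})\times\prod\mathrm{GL}(W_{bb'})$ acts
on the vector space $\A$ of connections.
\end{defn}

The components of a connection $M$ can be grouped in two ways:
\[
M[b,a']\colon\bigoplus_{a\sim b}V_{aa'}\to\bigoplus_{b'\sim a'}W_{bb'},\qquad
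M[a,b']\colon\bigoplus_{a'\sim b'}V_{aa'}\to\bigoplus_{b\sim a}W_{bb'}.
\]
We call the first maps \emph{blocks} and the second \emph{cross blocks}. Each component lies in one
block and one cross block. We always assume that all of these matrices are square and that $V\neq0$.

\begin{defn}
Inverting every block of $M$ gives a connection $\iota(M)$ from $W$ to $V$, for the opposite coloring
of both graphs. The \emph{inversion map} is $\Phi=\iota\circ\iota$.
\end{defn}

The map $\iota$ is birational, since it is undone by inverting the cross blocks. It respects gauge
equivalence.

\begin{ex}
Let $\Gamma$ be a star with a black center and $n$ white leaves, and let $\Gamma'$ be the same star
with the opposite coloring. A connection is a matrix of maps $M_{ij}\colon V_j\to W_i$. Its blocks
are the single entries, so the first $\iota$ is $I_2\circ I_3$. The result has one block, the whole
matrix, so the second $\iota$ is $I_1$. Thus $\Phi$ is Kontsevich's map.
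\end{ex}

\begin{ex}
If both graphs are cycles, a connection is a weighting of a square grid on a torus, and the blocks
are the $2\times2$ matrices on alternate faces. Up to signs and gauge, $\iota$ performs a
non-commutative square move at each of these faces, as in \cite{Ov}.
\end{ex}

Let $p,p'$ be positive eigenvectors of the adjacency matrices, with eigenvalues $\nu,\nu'$. For a
function $f$ on pairs of vertices, write
\[ \langle f\rangle=\sum p_c\,p'_{c'}\,f(c,c'). \]
Since blocks and cross blocks are square, we have $\nu\langle\dim V\rangle=\nu'\langle\dim W\rangle$
and $\nu'\langle\dim V\rangle=\nu\langle\dim W\rangle$. Hence $\nu=\nu'$. Recall that $\nu<2$ exactly
for the $ADE$ Dynkin diagrams, where $\nu=2\cos(\pi/h)$ and $h$ is the Coxeter number, and that
$\nu=2$ exactly for the affine diagrams.

\section{Dynkin Graphs and Periodicity}

In this section the spaces may be replaced by modules over any $\C$-algebra, such as a free skew
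field. For a Dynkin diagram, let $\varsigma$ be the diagram involution induced by $-w_0$.

\begin{thm}\label{thm:periodic}
Let $\Gamma,\Gamma'$ be Dynkin diagrams with Coxeter number $h$. If $\iota^h(M)$ is defined, then it
is gauge equivalent to $M$ relabeled by $(\varsigma,\varsigma')$. In particular, $\Phi^h$ acts
trivially on gauge classes. For $3\times3$ matrices, $\Phi^3$ acts trivially.
\end{thm}

\begin{proof}
Orient $\Gamma$ from white to black and $\Gamma'$ from black to white. We define a representation
$\mathcal N(M)$ of the product quiver with commuting squares. Its spaces are
\[
V_{aa'}\text{ at }(a,a'),\qquad W_{bb'}\text{ at }(b,b'),\qquad
H_{ab'}=\bigoplus_{b\sim a}W_{bb'}\text{ at }(a,b'),\qquad 0\text{ at }(b,a').
\]
The arrows $W_{bb'}\to H_{ab'}$ are the inclusions, and the arrows $V_{aa'}\to H_{ab'}$ are given by
$M$. Two such representations are isomorphic exactly when the connections are gauge equivalent.

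Let $R^-$ be the derived reflection functor \cite{BGP} at all sources of a bipartite quiver. It
replaces the space $X_c$ at each source by the cone of $X_c\to\bigoplus_{d\sim c}X_d$. Let $R^+$ be
its inverse, the reflection at all sinks. Both are given by tensoring with complexes of bimodules, so
they can be applied independently in the two factors. We claim that
\begin{equation}\label{eq:reflect}
(R^+\otimes R^-)\,\mathcal N(M)\cong\mathcal N(\iota M).
\end{equation}

Put $E_{aa'}=\bigoplus_{b\sim a,\,b'\sim a'}W_{bb'}$. The map $V_{aa'}\to E_{aa'}$ is injective
because the blocks of $M$ are. So $R^-$ in the second factor puts $E_{aa'}/V_{aa'}$ at $(a,a')$, and
it puts $H'_{ba'}=\bigoplus_{b'\sim a'}W_{bb'}$ at $(b,a')$. Next, $R^+$ in the first factor takes
the kernels of the surjections
\[
\bigoplus_{b\sim a}W_{bb'}\to H_{ab'},\qquad
\bigoplus_{b\sim a}H'_{ba'}=E_{aa'}\to E_{aa'}/V_{aa'}.
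\]
These kernels are $0$ and $V_{aa'}$. The new arrows $W_{bb'}\to H'_{ba'}$ are the inclusions, and the
new arrows $V_{aa'}\to H'_{ba'}$ are given by $M$. Now use $M[b,a']$ to identify $H'_{ba'}$ with
$\bigoplus_{a\sim b}V_{aa'}$. The arrows from $V$ become the inclusions, and the arrows from $W$ are
given by $\iota M$. This proves \eqref{eq:reflect}.

For a Dynkin quiver, the $h$-fold composition of $R^-$ sends each indecomposable projective $P_c$ to
$P_{\varsigma(c)}[1]$ (see \cite{MY,Kel}). Its bimodule complex is therefore a shift of an invertible
bimodule, and so comes from an isomorphism of path algebras. For a tree, such an isomorphism is a
relabeling up to an inner automorphism. Hence $(R^-)^h\cong\varsigma[1]$ and
$(R^+)^h\cong\varsigma[-1]$ as bimodule complexes. The shifts cancel in $(R^+\otimes R^-)^h$, which
gives the first statement. For $D_4$ we have $h=6$ and $\varsigma=\mathrm{id}$.
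\end{proof}

\section{Affine Graphs and the Spectral Sheaf}

\subsection{Equivariant Forms}

Let $U,U'$ be copies of $\C^2$, each with its symplectic form $\omega$. Let
$H\subset\mathrm{SL}(U)\times\mathrm{SL}(U')$ be a finite group, and let $\bV,\bW$ be $H$-modules.

\begin{defn}
A \emph{form} is an $H$-equivariant family of linear maps $K(x,y)\colon\bV\to\bW$ which is bilinear
in $x\in U$ and $y\in U'$. Its \emph{flattening} is the map $B\colon\bV\otimes U\to\bW\otimes U'$
with
\[ K(x,y)v=(1\otimes\omega(\cdot,y))\,B(v\otimes x). \]
If $B$ is invertible, we define a form $\hi K$ from $\bW$ to $\bV$ by
\[ (\hi K)(x,y)w=(1\otimes\omega(\cdot,x))\,B^{-1}(w\otimes y). \]
The gauge group is $\mathrm{Aut}_H(\bV)\times\mathrm{Aut}_H(\bW)$.
\end{defn}

Suppose that $\Gamma$ is affine. By the McKay correspondence \cite{McK}, its vertices are the
irreducible representations of a finite group $G\subset\mathrm{SL}(U)$, and
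$c\otimes U\cong\bigoplus_{d\sim c}d$. For adjacent $c,d$, fix a non-zero $G$-map
$\pi_{cd}\colon c\otimes U\to d$. Do the same for $\Gamma'$, and put
\[
H=G\times G',\qquad \bV=\bigoplus V_{aa'}\otimes a\otimes a',\qquad
\bW=\bigoplus W_{bb'}\otimes b\otimes b'.
\]
Given a connection $M$, tensor each component $V_{aa'}\to W_{bb'}$ with $\pi_{ab}\otimes\pi_{a'b'}$
and add the results. This gives a form $K_M$. By Schur's lemma, $M\mapsto K_M$ is a bijection from
connections to forms, and it identifies the gauge groups.

\begin{lem}\label{lem:mckay}
The form $\hi^{\,2}K_M$ is gauge equivalent to $K_{\Phi(M)}$, and one is defined whenever the other is.
\end{lem}

\begin{proof}
Define $\pi^\flat_{cd}\colon c\to d\otimes U$ by
$(1\otimes\omega(\cdot,x))\pi^\flat_{cd}(u)=\pi_{cd}(u\otimes x)$. The composition
$\pi_{cd}\pi^\flat_{dc}$ is a non-zero scalar $\gamma_{cd}$ on $d$. Taking traces, and using that
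$\omega$ is skew, gives $\gamma_{cd}\dim d=-\gamma_{dc}\dim c$.

The flattening of $K_M$ is the sum of the components of $M$ tensored with
$\pi_{ab}\otimes\pi^\flat_{a'b'}$. On the isotypic part of type $b\otimes a'$ it is the block
$M[b,a']$. It follows that $\hi K_M$ corresponds to $\iota M$ with the component $W_{bb'}\to V_{aa'}$
multiplied by $(\gamma_{ab}\gamma_{b'a'})^{-1}$. This rescales the rows and columns of each block of
$\iota M$. So after a second step we obtain $\Phi(M)$ with the component $V_{aa'}\to W_{bb'}$
multiplied by
\[
\frac{\gamma_{ab}\gamma_{b'a'}}{\gamma_{ba}\gamma_{a'b'}}
=\frac{\dim a}{\dim a'}\cdot\frac{\dim b'}{\dim b},
\]
which is a gauge transformation.
\end{proof}

\subsection{The Spectral Sheaf}

We regard a form as an equivariant map $\bV\otimes\OO(-1,-1)\to\bW\otimes\OO$ on
$S=\PP(U)\times\PP(U')$. Write $\mathcal K_K$ for its kernel and $\F_K$ for its cokernel. The
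\emph{spectral curve} is $C=\{\det K=0\}$.

\begin{prop}\label{prop:twist}
There are equivariant isomorphisms $\F_{\hi K}\cong\F_K(-1,1)$ and
$\mathcal K_{\hi K}\cong\mathcal K_K(-1,1)$. Moreover, $\det\hi K$ is a non-zero constant times
$\det K$.
\end{prop}

\begin{proof}
Consider the map
\[
\bV\otimes\OO(-1,0)\ \oplus\ \bW\otimes\OO(0,-1)\longrightarrow\bW\otimes U'\otimes\OO,\qquad
(v,w)\mapsto B(v\otimes x)+w\otimes y.
\]
The second summand embeds as a subbundle with quotient $\bW\otimes\OO(0,1)$. Dividing by it leaves
$K$ twisted by $\OO(0,1)$. After composing with $B^{-1}$, the first summand embeds as a subbundle
with quotient $\bV\otimes\OO(1,0)$. Dividing by it leaves $\hi K$ twisted by $\OO(1,0)$. Neither
reduction changes the kernel or cokernel, and each changes the determinant only by a constant.
\end{proof}

\begin{lem}\label{lem:beilinson}
Consider forms with $\det K\not\equiv0$.
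\begin{enumerate}
\item[$(a)$] Gauge transformations between two forms correspond bijectively to equivariant
isomorphisms between their sheaves.
\item[$(b)$] An equivariant pure one-dimensional sheaf $\F$ is isomorphic to some $\F_K$ if and only
if $\F(-1,0)$ and $\F(0,-1)$ have no cohomology. In a connected flat family of such sheaves, the
modules $\bV,\bW$ are constant and $K$ can locally be chosen algebraically.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\OO(-1,-1)$ has no cohomology, a map of sheaves lifts uniquely to their two-term resolutions.
This proves $(a)$. The resolution also shows that $\F_K(-1,0)$ and $\F_K(0,-1)$ have no cohomology.

Conversely, assume this vanishing for $\F$. Multiplication by general linear forms shows that
$H^0(\F(-1,-1))=0$ and $H^1(\F)=0$. The Koszul resolution of the diagonal of $S$ is equivariant, and
its Beilinson spectral sequence reduces to an exact sequence
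\[ 0\to H^1(\F(-1,-1))\otimes\OO(-1,-1)\to H^0(\F)\otimes\OO\to\F\to0. \]
In a flat family the two cohomology groups form vector bundles with an $H$-action, which gives the
last claim.
\end{proof}

\subsection{Linearization}

\begin{thm}\label{thm:affine}
Let $\Gamma,\Gamma'$ be affine, and let $M$ be a connection such that $\iota^m(M)$ is defined for all
$m\in\mathbb Z$. Then there are an integer $k\geq1$, a connected commutative algebraic group
$\mathcal G$, and an element $T$ generating a dense subgroup, with the following property. An open
subset of $\mathcal G$ containing all powers of $T$ maps algebraically to gauge classes of
connections, and $T^m$ maps to the class of $\Phi^{km}(M)$. If the spectral curve is smooth, then
$\mathcal G$ is an abelian variety and this map is injective.
\end{thm}

\begin{proof}
Put $K=K_M$. By \textbf{Proposition \ref{prop:twist}}, the sheaf $\mathcal K_K(-m,m)$ embeds in a sum
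of copies of $\OO(-1,-1)$ for every $m$. If $\mathcal K_K\neq0$, its twists have unbounded degree on
a general fiber $\{x\}\times\PP(U')$, which is impossible. So $\det K\not\equiv0$, and $\F=\F_K$ is a
pure sheaf on $C$.

Suppose that $\OO(-1,1)$ has non-zero degree on a component of $C$. Take a non-zero subsheaf
$\F_1\subset\F$ supported on that component. Then $\chi(\F_1(-m-1,m))>0$ for some $m$, so
$\F(-m-1,m)$ has a section. This contradicts \textbf{Lemma \ref{lem:beilinson}} applied to
$\hi^{\,m}K$. Hence $\OO(-1,1)$ has degree zero on every component.

Let $q\colon C\to\overline C=C/H$ be the quotient. If $k$ is divisible by $|H|$, then all stabilizers
act trivially on the fibers of $\OO(-2k,2k)$. So this bundle is $q^*T$ for a line bundle $T$ on
$\overline C$. Since $T$ has degree zero on every component, it lies in the algebraic group
$\Pic^0(\overline C)$ \cite[\S9.2]{BLR}. Let $\mathcal G$ be the closure of the subgroup generated by
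$T$, and replace $k$ by a multiple so that $\mathcal G$ is connected.

The sheaves $\F\otimes q^*L$, for $L\in\mathcal G$, form a flat family (\'etale locally on
$\mathcal G$). The vanishing in \textbf{Lemma \ref{lem:beilinson}}$(b)$ is an open condition, and it
holds at $L=T^m$, where we get the sheaf of $\Phi^{km}(M)$. This gives the required map. If $C$ is
smooth, then so is $\overline C$, and $\F$ is a line bundle on $C$. In that case $L$ is determined by
the equivariant bundle $\F\otimes q^*L$.
\end{proof}

\begin{rmk}
The proof works for forms over any finite $H\subset\mathrm{SL}(U)\times\mathrm{SL}(U')$, whether or
not it is a product. Abelian groups give square moves on twisted square grids, the kind of network
used for the pentagram map.
\end{rmk}

\section{Invariants and Integrability of the $4\times4$ Map}

\subsection{The Spectral Curve}

We now take $n=4$, with entries $M_{ij}\in\mathrm{Mat}_N(\C)$. Let $X_N$ be a birational model of the
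quotient of $\A=\mathrm{Mat}_{4N}(\C)$ by the gauge group. Both graphs are $\widetilde D_4$, so $G$
and $G'$ are quaternion groups. Concretely, let
\[
\sigma_1=\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad
\sigma_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\sigma_3=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\sigma_4=\sigma_2\sigma_3.
\]
The group $G$ is generated by $\sqrt{-1}\,\sigma_2$ and $\sqrt{-1}\,\sigma_3$, and its four
characters $\chi_i$ satisfy $\sigma_ig=\chi_i(g)g\sigma_i$.

Put $x_i=\sigma_ix$ and $y_j=\sigma_jy$. Using $\omega$, write an element of $\bV$ as four linear
maps $v_j\colon U\to\C^N$. Then $K_M$ is the $8N\times8N$ matrix
\begin{equation}\label{eq:lax}
K_M(x,y)v=\Big(\sum_{j=1}^4M_{ij}\,v_j(x_i)\otimes y_j\Big)_{i=1,\dots,4}.
\end{equation}
Its transpose has the same shape, with the roles of $x$ and $y$ exchanged.

The cross-ratio $s$ of $x_1,\dots,x_4$ identifies $\PP(U)/G$ with $\PP^1$. The quotient map has
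degree $4$ and is branched over the three points where the $x_i$ coincide in pairs. The pullback of
$\OO(1)$ is $\OO(4)$, equivariantly, since $G$ has two invariant quartics with no common zero. Define
$t$ from $y$ in the same way. We get the quotient map $q\colon S\to\overline S=\PP^1\times\PP^1$,
which is branched over six lines.

The group $H$ acts on $\bV$ and $\bW$ with determinant $1$. Hence $\det K_M$ is $H$-invariant, and
\[ \det K_M(x,y)=P_M(s,t) \]
for a polynomial $P_M$ of bidegree $(2N,2N)$. Its zero set is $\overline C=C/H$, which has arithmetic
genus $g=(2N-1)^2$.

\begin{thm}\label{thm:main}
For every $N\geq1$, the variety $X_N$ has dimension $8N^2+1$, and Kontsevich's map $\Phi$ has the
following properties.
\begin{enumerate}
\item[$(a)$] The ratios of the coefficients of $P_M$ give $4N^2+4N$ algebraically independent
invariants of $\Phi$.
\item[$(b)$] A general level set is a finite union of varieties birational to the Jacobian of the
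smooth curve $\overline C$. On each of them, $\Phi^2$ is translation by $\OO(-1,1)|_{\overline C}$.
\item[$(c)$] There is a rational Poisson bracket of rank $2g$ on $X_N$, preserved by $\Phi^2$, for
which the invariants are in involution. Thus $\Phi^2$ is Liouville integrable.
\item[$(d)$] The Zariski closure of a very general orbit of $\Phi$ is the union of exactly two of
these Jacobians. Every rational invariant of $\Phi$ is algebraic over those in $(a)$.
\end{enumerate}
\end{thm}

For $N=1$, part $(d)$ is Kontsevich's observation about two elliptic curves. We prove the theorem
after showing that $C$ is smooth.

\subsection{Smoothness}

\begin{lem}\label{lem:lines}
For general $M$, the curve $\overline C$ meets each of the six branch lines in $2N$ distinct points,
none of which lies on another branch line.
\end{lem}

\begin{proof}
The condition is open, so one example for each line is enough. By symmetry, consider the line on
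which $x_1,x_2$ are proportional and $x_3,x_4$ are proportional. On this line \eqref{eq:lax} splits
into two $4N\times4N$ matrices. One involves the rows $i=1,2$ of $M$, and the other the rows $i=3,4$.

For $N=1$, the first matrix has columns $m_j\otimes y_j$, up to rescaling rows, where
$m_j=(M_{1j},M_{2j})$. Its determinant is, up to sign,
\[ [m_1m_2][m_3m_4][y_1y_3][y_2y_4]-[m_1m_3][m_2m_4][y_1y_2][y_3y_4], \]
where brackets denote $2\times2$ determinants. This is linear in $t$, and it vanishes when $t$ is the
cross-ratio of $m_1,\dots,m_4$. The second matrix gives the cross-ratio formed from the other two
rows. These two roots can be chosen freely. A direct sum of $N$ such examples has the required
property.
\end{proof}

Let $S^\circ\subset S$ be the complement of the preimages of the branch lines. On $S^\circ$ the $x_i$
are pairwise independent, and so are the $y_j$. Let $\A^\circ\subset\A$ be the set where all $M_{ij}$
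are invertible.

\begin{lem}\label{lem:pairing}
Let $(M,x,y)\in\A^\circ\times S^\circ$. Let $v$ and $\eta$ be non-zero vectors in the right and left
kernels of $K_M(x,y)$. Then the linear function $\dot M\mapsto\eta\,K_{\dot M}(x,y)\,v$ on $\A$ is
non-zero.
\end{lem}

\begin{proof}
Write $\eta$ as four linear maps $\eta_i\colon U'\to(\C^N)^*$. The function is
$\sum_{i,j}\eta_i(y_j)\dot M_{ij}v_j(x_i)$. So we need a pair $(i,j)$ for which both $v_j(x_i)$ and
$\eta_i(y_j)$ are non-zero.

Let $Z$ be the set of pairs with $v_j(x_i)\neq0$. A non-zero linear map $v_j$ kills at most one
$x_i$, so each non-empty column of $Z$ has at least three elements. A relation
$\sum_jM_{ij}v_j(x_i)\otimes y_j=0$ cannot have exactly one or two non-zero terms, so the same holds
for rows. Hence $|Z|\geq9$. By symmetry, at least nine pairs have $\eta_i(y_j)\neq0$. There are only
sixteen pairs, so the two sets meet.
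\end{proof}

\begin{prop}\label{prop:smooth}
For general $M$, the curves $C$ and $\overline C$ are smooth.
\end{prop}

\begin{proof}
By \textbf{Lemma \ref{lem:lines}}, $\overline C$ crosses the branch lines transversally and avoids
their intersections. So $C$ is smooth outside $S^\circ$.

Consider a point of $\A^\circ\times S^\circ$ where $K$ has corank $r\geq2$. By
\textbf{Lemma \ref{lem:pairing}}, the linear map sending $\eta\otimes v$ to the function above kills
no non-zero decomposable tensor. The Segre variety $\PP^{r-1}\times\PP^{r-1}$ has dimension $2r-2$,
so this map has rank at least $2r-1\geq3$. The covectors $\eta\,(dK)\,v$ vanish on the tangent space
of the locus of corank $r$. That locus therefore has codimension at least $3$ in
$\A^\circ\times S^\circ$, and it cannot dominate $\A^\circ$.

Where the corank is $1$, the derivative of $\det K$ is a non-zero multiple of $\eta\,(dK)\,v$, which
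is non-zero by the same lemma. So the hypersurface $\det K=0$ in $\A^\circ\times S^\circ$ is smooth
there. Generic smoothness shows that $C$ is smooth for general $M$, and then so is its quotient
$\overline C$.
\end{proof}

\subsection{Complete Integrability}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The curve $\overline C$ is invariant by \textbf{Lemma \ref{lem:mckay}} and
\textbf{Proposition \ref{prop:twist}}. Fix a smooth spectral curve as in
\textbf{Lemma \ref{lem:lines}}. For every $M$ with this curve, $\F_M:=\F_{K_M}$ is an equivariant
line bundle on the connected curve $C$. By \textbf{Lemma \ref{lem:beilinson}}$(a)$, the stabilizer of
$M$ in the gauge group is $\C^*$. Hence $\dim X_N=16N^2-(8N^2-1)=8N^2+1$.

\medskip
$(b)$ The center of $H$ acts on all the $\F_M$ by the same character, and it is the stabilizer of all
but finitely many points of $C$. Call the collection of characters by which the stabilizers act on
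the fibers of $\F_M$ its \emph{type}. There are finitely many types. Two equivariant line bundles of
the same type differ by $q^*L$ for a unique $L\in\Pic(\overline C)$. All the $\F_M$ have the same
Euler characteristic, so $\deg L=0$.

By \textbf{Lemma \ref{lem:beilinson}}, the gauge classes of a given type therefore form an open
subset of a torsor under $\Pic^0(\overline C)$. The map $\Phi^2$ tensors $\F_M$ with
$\OO(-4,4)=q^*\OO(-1,1)$. This proves $(b)$.

\medskip
$(a)$ The level sets have dimension $g$. So the spectral curves form a family of dimension
\[ 8N^2+1-(2N-1)^2=4N^2+4N. \]
This is the dimension of the linear system $|\OO(2N,2N)|$. Hence a general curve of this bidegree
occurs, and the invariants are independent.

\medskip
$(c)$ Let $\mathcal J$ be the variety of pairs $(\overline C,L)$, where $\overline C$ is a smooth
curve of bidegree $(2N,2N)$ and $L$ is a line bundle on it of fixed degree. We use the following
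standard result (\cite{Bea}, \cite[\S8]{DM}; see \cite{GI} for toric surfaces). The bivector
$\theta=st\,\partial_s\wedge\partial_t$ defines a Poisson structure on $\mathcal J$ through the map
\[
T^*\mathcal J=\mathrm{Ext}^1_{\overline S}(L,L\otimes\omega_{\overline S})
\xrightarrow{\ \theta\ }\mathrm{Ext}^1_{\overline S}(L,L)=T\mathcal J.
\]
It has generic rank $2g$, and functions of the curve are in involution. The formula shows that
tensoring with a line bundle on $\overline S$ preserves it.

The center of $H$ acts trivially on $\F_M(0,1)$, so $L_M=(q_*\F_M(0,1))^H$ is a line bundle on
$\overline C$. By $(a)$ and $(b)$, the rational map $M\mapsto(\overline C,L_M)$ from $X_N$ to
$\mathcal J$ is dominant and generically finite. It carries $\Phi^2$ to tensoring with $\OO(-1,1)$.
A Poisson bracket extends uniquely to a finite extension of fields of characteristic zero. So we get
a bracket on $X_N$, and by uniqueness it is preserved by $\Phi^2$. Since
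$4N^2+4N=\dim X_N-g$, we have Liouville integrability.

\medskip
$(d)$ Let $\mathcal C\subset\overline S\times|\OO(2N,2N)|$ be the universal curve, and let $\tau$ be
the class of $\OO(-1,1)$ on its generic fiber. Curves that are not integral have codimension at least
$2$ in the linear system. So if $m\tau=0$, then $\OO(-m,m)$ is isomorphic on $\mathcal C$ to a
pullback from the linear system. But $\mathcal C$ is a projective bundle over $\overline S$, and this
forces $m=0$. Thus $\tau$ has infinite order.

The identity component of the closure of $\mathbb Z\tau$ is then a non-zero abelian subvariety of the
generic Jacobian. It gives a monodromy-invariant subspace of $H^1(\overline C,\mathbb Q)$. Since
$H^1(\overline S,\mathbb Q)=0$, Lefschetz's theorem says that the monodromy acts irreducibly
\cite[\S3.2]{Voi}. So the multiples of $\tau$ are dense in the Jacobian of a very general curve.

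Finally, $\Phi$ tensors $\F_M$ with $\OO(-2,2)$. An element of order $4$ in $G$ acts by $-1$ on the
fibers of this bundle over its fixed points, so $\Phi$ changes the type. The orbit closure thus has
exactly two components. A rational invariant is constant on these, and so it is algebraic over the
invariants in $(a)$.
\end{proof}

\begin{rmk}
\textbf{Proposition \ref{prop:twist}} also holds, for kernels and cokernels, over the free skew field
on the sixteen entries. Fix general $u_0,u_1\in U$ and treat $y$ as a central variable. The cokernel
of $K(u_1-zu_0,y)$ is the module on which $z$ acts by
\[ \mathsf L(y)=K(u_1,y)K(u_0,y)^{-1}. \]
So $\Phi$ conjugates the $8\times8$ Lax matrix $\mathsf L(y)$. The Taylor coefficients of
$\operatorname{tr}\mathsf L(y)^k$ are therefore invariant modulo commutators, which is the notion of
non-commutative invariant used in \cite{Ov}.
\end{rmk}

\section{Degree Growth for the Remaining Graphs}

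\begin{thm}\label{thm:wild}
Suppose that $\nu>2$ and that all the spaces $V_{aa'},W_{bb'}$ are non-zero. Define $\kappa>1$ by
$\kappa+\kappa^{-1}=\nu^2-2$. Every gauge-invariant rational function $f$ on $\A$ satisfies
$\deg(f\circ\Phi^k)=O(\kappa^{2k})$, and some such $f$ satisfies
$\deg(f\circ\Phi^k)\geq c\,\kappa^{2k}$ with $c>0$.
\end{thm}

For Kontsevich's map we have $\nu^2=n$. So for $n\geq5$ and every $N$, the growth rate is the larger
root of $\lambda^2-(n^2-4n+2)\lambda+1$. This is the number found in \cite{BT} for scalar entries.

\subsection{Singularities}

The determinants of the blocks and cross blocks are irreducible polynomials on $\A$. They are
pairwise distinct, because $\Gamma$ is not a single edge. Below, \emph{generic} means generic over
$\overline{\mathbb Q}$.

Call an arc $M(z)$ \emph{good} if it is regular at $z=0$, the point $M(0)$ lies in no gauge-invariant
$\overline{\mathbb Q}$-subvariety of codimension at least $2$, and the arc is transversal to any
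gauge-invariant $\overline{\mathbb Q}$-divisor through $M(0)$. If the blocks of $M(0)$ are
invertible, then $\iota$ is a local isomorphism there, and $\iota M(z)$ is again good. Otherwise
exactly one block is singular, and its determinant has a simple zero.

\begin{lem}\label{lem:confine}
Let $M(z)$ be good, and suppose that the block $\beta=(b,a')$ is singular at $z=0$.
\begin{enumerate}
\item[$(a)$] The determinant of the block $(a,b')$ of $\iota M$ has a simple pole if $a\sim b$ and
$b'\sim a'$. The other block determinants are units.
\item[$(b)$] Multiply one suitable basis vector of $V_{aa'}$ by $z^{-1}$ for each $a\sim b$, and one
of $W_{bb'}$ by $z$ for each $b'\sim a'$. In the new bases, the determinant of the block $\beta$ of
$\iota^2M$ has a simple pole, and the other block determinants are units.
\item[$(c)$] In the new bases, $\iota^3M$ is good.
\end{enumerate}
In $(a)$ and $(b)$, the components have at most simple poles.
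\end{lem}

\begin{proof}
We have $\iota M=z^{-1}vw+R+O(z)$, where $v$ spans the kernel of $M(0)[\beta]$, $w$ spans its left
kernel, and $vw$ is placed in $\beta$. Giving the corank one matrix $M(0)[\beta]$ is equivalent to
giving the lines through $v$ and $w$, together with the $\beta$-part of $R$ modulo terms
$v\xi+\xi'w$. So, after a constant gauge transformation, these data and the rest of $R$ are generic.
In particular, all the parts $v_a\in V_{aa'}$ and $w_{b'}\in W_{bb'}^*$ are non-zero.

Gauge transformations $1+O(z)$ then add arbitrary terms $v\xi+\xi'w$ to $R$. We may therefore assume
that each $v_a$ is a first basis vector, each $w_{b'}$ is a first coordinate, and $R$ is generic.

A block $(a,b')$ with $a\sim b$ and $b'\sim a'$ contains exactly one entry with a pole. It has the
shape
\[ \begin{pmatrix}z^{-1}+r&\rho\\ \xi&D\end{pmatrix}+O(z). \]
The other blocks are regular and generic. This proves $(a)$.

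Invert the displayed block, and multiply its first row and first column by $z^{-1}$. The result is
\[ \begin{pmatrix}z^{-1}-r+\rho D^{-1}\xi&-\rho D^{-1}\\ -D^{-1}\xi&D^{-1}\end{pmatrix}+O(z). \]
These rescalings, taken over all such blocks, are exactly the change of basis in $(b)$. Indeed, every
component leaving one of the spaces $V_{aa'}$ with $a\sim b$, or entering one of the spaces $W_{bb'}$
with $b'\sim a'$, lies in one of these inverted blocks.

The new constant term is a birational function of the old one, so it is generic. Thus $\iota^2M$ has
a rank one pole in the block $\beta$, of the same shape as the pole of $\iota M$, with a generic
constant term. This proves $(b)$. Reversing the first paragraph, $\iota^3M$ is regular, and up to
gauge it crosses the divisor of the cross block $\beta$ transversally at a generic point. This proves
$(c)$.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
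Take a generic line in $\A$, and view it as a connection $M^0$ from $V\otimes\OO(-1)$ to
$W\otimes\OO$ over $\PP^1$. It is good at every point. Put $M^m=\iota^mM^0$. At each step we exchange
the source and target bundles, and modify them as in \textbf{Lemma \ref{lem:confine}}$(b)$ at the
points which were singular two steps earlier. By induction, at each point $M^m$ is either good or in
one of the states $(a)$, $(b)$ of that lemma.

Let $n_m(\beta)$ be the number of points at which $M^m$ is good and its block $\beta$ is singular.
Put $N_m=\langle n_m\rangle$, with $N_{-1}=N_{-2}=0$, and
\[ Y_m=\langle\text{degrees of the target bundles}\rangle-\langle\text{degrees of the source bundles}\rangle. \]
Counting the zeros and poles of the block determinants gives the first equation below. Counting the
modifications gives the second:
\[ \nu Y_m=N_m-\nu^2N_{m-1}-N_{m-2},\qquad Y_{m+1}=-Y_m-2\nu N_{m-1}. \]
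Eliminating $Y$, the differences $\Delta_m=N_m-N_{m-1}$ satisfy
\[ \Delta_{m+1}=(\nu^2-2)\Delta_m-\Delta_{m-1},\qquad \Delta_{-1}=0,\quad \Delta_0=\nu\langle\dim V\rangle>0. \]
Therefore $N_m$ grows like $\kappa^m$. Since the $n_m(\beta)$ are non-negative, each of them is
$O(\kappa^m)$, and so are the degrees of all the bundles.

A gauge-invariant rational function $f$ is a ratio of two semi-invariant polynomials of the same
weight. Evaluated on $M^{2k}$, each is a rational section of a line bundle of degree
$O(\kappa^{2k})$, with $O(\kappa^{2k})$ poles of bounded order. This gives the upper bound.

For the lower bound, let $|\cdot|$ denote the size of a square matrix, and put
\[ f=\prod_{b,a'}\big(\det M[b,a']\big)^{|M[b,a']|}\Big/\prod_{a,b'}\big(\det M[a,b']\big)^{|M[a,b']|}. \]
At $V_{aa'}$, the numerator and denominator both have weight
$-\sum_{b\sim a,\,b'\sim a'}\dim W_{bb'}$, and similarly at $W_{bb'}$. So $f$ is gauge invariant. The
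function $f(M^{2k})$ vanishes at every point counted by $n_{2k}$. Its degree is therefore at least a
positive constant times $N_{2k}$.
\end{proof}

\section{Conclusions and Suggestions for Future Work}

For Kontsevich's map the picture is now the same for entries of every size $N$. The map is periodic
for $n\leq3$, completely integrable for $n=4$, and has positive entropy for $n\geq5$. The same
division holds for inversion maps on general pairs of graphs, in the sense of
\textbf{Theorems \ref{thm:periodic}, \ref{thm:affine}, and \ref{thm:wild}}.

Two questions remain. First, for general affine graphs we proved linearization, but we established
Liouville integrability only for Kontsevich's map. To extend it, one should determine the dimensions
$V,W$ for which a general spectral curve is smooth and transversal to the branch lines.

Second, the Poisson bracket in \textbf{Theorem \ref{thm:main}} is constructed separately for each
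$N$. It would be interesting to know whether these brackets are induced by a single bracket on the
cyclic space of the free skew field, as the brackets of \cite{Ov,AOS} are.

\end{document}
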